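# The identity of the sandpile group of the square grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the identity of the sandpile group of the $N\times N$ grid, with a polynomial rate of convergence, and identify its periodic pattern near almost every point. For even $N$, its central square of constant height 2 has side $(\alpha+o(1))N$, where $\alpha=0.41684\ldots$ is the real root of $(1-\alpha)(2-\alpha)(3-2\alpha)=2$. We also prove, for every $m$, the observation of Dhar, Ruelle, Sen and Verma that the identity of side $2m+1$ is obtained from that of side $2m$ by inserting one row and one column.

## 1. Introduction

Put $n=(N+1)/2$ and $\Lambda_N=\{z\in(\mathbb Z+n)^2:|z|_\infty<n\}$. This is the $N\times N$ grid centred at the origin, and its outer boundary is the sink. Let $\Delta f(z)=\sum_{z'\sim z}(f(z')-f(z))$. The identity $e_N$ of the sandpile group is the unique recurrent configuration of the form
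$$e_N=\Delta u_N,\qquad u_N\text{ integer valued},\qquad u_N=0\text{ outside }\Lambda_N .$$

### Previous work

Chapman, Garcia, García-Puente, Malandro and Smith [C+] describe the identity of every sink-distance-regular graph and point to the grid as an open case. On the grid, Dhar, Ruelle, Sen and Verma [DRSV] observed a fractal structure, a central square of constant height, and a simple relation between $e_{2m}$ and $e_{2m+1}$. The central square is also listed as an open problem in [H+]. The best previous results are these.

* Pegden and Smart [PS1, PS2] proved that such problems have scaling limits, characterized implicitly by a PDE. Levine, Pegden and Smart [LPS1, LPS2] described this PDE by an Apollonian packing.
* Pegden and Smart [PS2] found the explicit limit and the patterns for a simpler configuration on the square, the recurrent representative of the all-ones configuration. Melchionna [M] treated the identity on certain ellipses.
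* Kaiser [K] recently proved that, for large even $N$, $e_N$ has a central square of 2's of side at least $cN$, for an unspecified $c>0$.

Sportiello [S] announced an explicit limit shape for $e_N$ in 2015. It is remarked in [PS2] that his ansatz can be used to adapt the methods of that paper, but I know of no published proof. Priority for predicting the shape is his. I have not been able to compare his formulas, which as I recall also involve a cubic field, with those below.

### Results

Let $\alpha=0.41684\ldots$ be the unique real root of $(1-\alpha)(2-\alpha)(3-2\alpha)=2$. It is close to $5/12$, but irrational.

**Theorem A (scaling limit).** Let $\bar u\in C^1([-1,1]^2)$ be the explicit function constructed in Section 3.

1. There is $\delta\in(0,1)$ such that $\max_{z\in\Lambda_N}|u_N(z)-n^2\bar u(z/n)|=O(N^{2-\delta})$.
2. The function $\bar u$ is quadratic on each of countably many disjoint open *patches*, whose union has full measure. One patch is $(-\alpha,\alpha)^2$. Each patch $\Pi$ has a doubly periodic pattern with the following property. For every fixed $\rho$, and all but $o(N^2)$ sites $z\in n\Pi$, the identity $e_N$ agrees with a translate of the pattern on the ball of radius $\rho$ about $z$.
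3. The mean height of $e_N$ tends to
$$\frac{3(2-\alpha)}2-\frac1{14(2-\alpha)}=2.3296\ldots$$

**Theorem B (central square).** For even $N$, the largest centred square on which $e_N$ is identically 2 has side $\alpha N+O(N^{1-\delta/2})$.

**Theorem C (odd and even sides).** For every $m\ge1$, deleting the middle row and column of $e_{2m+1}$ gives $e_{2m}$. The deleted cross has height 0 at the centre and heights in $\{1,2,3\}$ elsewhere. For large $m$, its arms have height 1 where they cross the central square of Theorem B.

Theorems B and C are statements about every site and allow no defects. I do not claim that $\delta$ is optimal, or that the noncentral patches are free of defects.

The notations $\lesssim$ and $\asymp$ hide absolute constants.

## 2. Preliminaries

A finite nonempty set $F$ is *forbidden* for a configuration $e$ if $e(z)<\deg_F(z)$ for all $z\in F$, where $\deg_F$ counts neighbours in $F$. By Dhar's criterion [D], a stable configuration is recurrent if and only if it has no forbidden set.

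Call an integer-valued function $f$ *recurrent on $D$* if $\Delta f\le3$ on $D$ and $\Delta f$ has no forbidden subset of $D$. This holds if $\Delta f\equiv2$, since every finite nonempty set has a site of degree at most 2. The following comparison principle is standard.

**Lemma 1.** Let $D$ be finite, with outer boundary $\partial D$. Let $f$ be recurrent on $D$, and let $g$ be integer valued with $\Delta g\le3$ on $D$. Then $\max_D(f-g)\le\max_{\partial D}(f-g)$.

*Proof.* Otherwise the set $F$ of maximizers of $f-g$ lies in $D$. On $F$ we have $\Delta f\le\Delta g-(4-\deg_F)<\deg_F$, so $F$ is forbidden. ∎

### Circles

Identify $\mathbb R^2$ with $\mathbb C$. Let $\mathcal B$ be the Apollonian packing generated by the lines $L_0=\{\operatorname{Re}c=0\}$ and $L_2=\{\operatorname{Re}c=2\}$ and the unit circle centred at 1. A circle with centre $c$ and radius $r$ has coordinates $(k,\omega)=(1/r,c/r)$. The lines have coordinates $L_0=(0,-1)$ and $L_2=(0,1)$. Put
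$$[C,C']=k\omega'-k'\omega .$$
If $C$ and $C'$ are tangent, then $|[C,C']|=k+k'$.

We use Descartes' theorem in two forms [LMW]. If $C_1,C_2,C_3$ are mutually tangent, the coordinates of the two members tangent to all three sum to $2(C_1+C_2+C_3)$. If at most one of the three is a line, the circle $C_4$ inscribed in their bounded interstice has
$$k_4=\sigma+2\sqrt{k_1k_2+k_2k_3+k_3k_1}\in[\sigma,3\sigma],\qquad\sigma=k_1+k_2+k_3. \tag{1}$$

To a circle $C$ associate the symmetric real-linear map
$$H_Cz=\tfrac12(rz+c\bar z),$$
which has trace $r$.

### Two cited results

The next two results are shifted to our convention that stable heights are at most 3.

**(F1)** ([LPS2, Theorem 1.2], [PS2, §2.4].) For each circle $C\in\mathcal B$ there are a recurrent $o_C:\mathbb Z^2\to\mathbb Z$ and a quadratic polynomial $q_C$ with Hessian $I+H_C$, such that $o_C-q_C$ is periodic under the lattice $\{z\in\mathbb Z^2:H_Cz\in\mathbb Z^2\}$.

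**(F2)** ([PS2, Theorem 10].) For each $C$ there is a constant $A$ with the following property. Let $\eta,\rho\ge A$ and $R\ge A\eta\rho$. Suppose that $f$ is recurrent and $|f-o_C|\le\eta^2$ on the ball of radius $R$. Then, for all but a fraction $A\eta\rho/R$ of the sites $z$ in the ball of radius $R-\rho$, the configuration $\Delta f$ agrees with a translate of $\Delta o_C$ on the ball of radius $\rho$ about $z$.

The coordinates $(k,\omega)$ are integral, so $o_C-q_C$ is a function on a torus of side $2k$. Its Laplacian is bounded by 3 in absolute value. Summing the Laplacian over a superlevel set bounds every edge increment by $12k^2$. After adjusting the constant term of $q_C$, we therefore have
$$|o_C-q_C|\le24k^3. \tag{2}$$

## 3. Construction of the limit

We construct the vector field $G=\nabla\bar u-z$ on the octant $\mathcal O=\{0\le y\le x\le1\}$ by repeatedly subdividing triangles called cells.

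A *cell* is a counterclockwise triangle, some of whose sides are labelled by members of $\mathcal B$. Each side labelled by a circle carries an *ear*, which is a triangle erected outward on that side and has the same label. The other two sides of an ear are its *legs*, and they meet at its *apex*. A cell together with its ears is a *block*.

There are two kinds of cell. The first kind and its subdivision come from [LPS1, PS2]; for the square roots used to describe it, compare [St, LPS2]. The second kind handles the diagonal of the square and produces the cubic equation.

### 3.1 Apollonian cells

Let $C_1,C_2,C_3\in\mathcal B\setminus\{L_0\}$ be mutually tangent, with inscribed circle $C_4$. An *Apollonian cell* of scale $\lambda>0$ is a counterclockwise triangle $Z_1Z_2Z_3$ with
$$Z_3-Z_2=\lambda s_1,\quad Z_1-Z_3=\lambda s_2,\quad Z_2-Z_1=\lambda s_3,\qquad s_j^2=[C_j,C_4].$$
The side opposite $Z_j$ has label $C_j$, and its ear has apex $K_j=Z_j-i\lambda s_j$.

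**Lemma 2.**

1. The cell is acute and has area $\lambda^2k_4/2$. The $j$th ear points outward and has area $\lambda^2k_j/2$.
2. $[C_1,C_2]=(s_2-is_1)^2$, and cyclically.
3. Let $Bz=\frac12(-r_4z+c_4\bar z)$. If $C_j$ is a circle, then $Bs_j=H_{C_j}s_j$. If $C_j=L_2$, then $s_j$ is imaginary and $\operatorname{Im}(Bs_j)=-\operatorname{Im}s_j$.

*Proof.* We have $|s_j|^2=k_j+k_4$. Together with (1), this gives acuteness, and Heron's formula gives $\operatorname{Im}(\bar s_1s_2)=k_4$. The outward height of $K_j$ over its side is then $\lambda|s_j|-\lambda k_4/|s_j|=\lambda k_j/|s_j|$. This proves part 1.

For part 2, substitute $k_j=|s_j|^2-k_4$ in
$$k_4[C_1,C_2]=k_2s_1^2-k_1s_2^2$$
to obtain $k_4(s_2^2-s_1^2-2is_1s_2)$.

For part 3, if $C_j$ is a circle then
$$2k_jk_4(H_{C_j}-B)s_j=|s_j|^2s_j-s_j^2\bar s_j=0.$$
If $C_j=L_2$, use $s_j^2=-k_4$ and $r_4+\operatorname{Re}c_4=2$. ∎

**Subdivision.** Let $Z_0$ be the centroid and put $W_j=Z_0-i\lambda s_j/3$. The *central triangle* is $W_1W_2W_3$, and the *new label* is $C_4$. There are three children, each of scale $\lambda/3$. One is $W_2W_1Z_3$, with labels $(C_1,C_2,C_4)$. The other two are obtained cyclically.

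We check that this child is an Apollonian cell. With $t=s_2-is_1$, its side vectors are
$$s_1'=s_1-t,\qquad s_2'=s_2-it,\qquad s_3'=i(s_2-s_1).$$
Its inscribed circle is $C_5=2(C_1+C_2+C_4)-C_3$. Lemma 2(2) gives
$$\begin{aligned}
[C_1,C_5]&=2t^2+2s_1^2-(s_1+t)^2=(s_1')^2,\\
[C_2,C_5]&=2(it)^2+2s_2^2-(s_2+it)^2=(s_2')^2,\\
[C_4,C_5]&=-2s_1^2-2s_2^2+(s_1+s_2)^2=(s_3')^2 .
\end{aligned}$$
It is counterclockwise because $\operatorname{Im}(\overline{s_3'}s_1')=|s_3'|^2-k_4=k_5>0$. Its three apexes are
$$\tfrac13(2Z_3+K_1),\qquad\tfrac13(2Z_3+K_2),\qquad Z_0. \tag{3}$$

### 3.2 Farey cells

Put $\kappa=1/(1-\alpha)=1.7148\ldots$, so that $2\kappa^3-\kappa^2-3\kappa-2=0$. Define
$$\beta=\frac1{2\kappa-1}=0.4115\ldots,\qquad a=1-2\beta=0.1768\ldots,\qquad b=1-\frac{2\beta}\kappa=0.5199\ldots$$
These satisfy
$$\kappa(1-a)=1+\beta,\qquad\kappa+1-(2\kappa+1)b=\beta,\qquad a\kappa+b=2\beta. \tag{4}$$
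The first identity is immediate. Each of the other two reduces to the cubic equation.

For a reduced fraction $p/q\in[0,\infty]$, let $F_{p/q}=(q^2,\,1-2ipq)\in\mathcal B$. These are Ford circles tangent to $L_0$, together with $F_{1/0}=L_2$. For $q>0$,
$$H_{F_{p/q}}=\begin{pmatrix}1/q^2&-p/q\\-p/q&0\end{pmatrix}.$$
Suppose $p_2q_1-p_1q_2=1$, and write $F_j=F_{p_j/q_j}$. Then $[F_1,F_2]=(q_1-iq_2)^2$.

A *Farey cell* of scale $l>0$ for this pair is a triangle $PMQ$, with $P$ on the diagonal $x=y$, such that
$$\begin{aligned}
M-P&=l\,[\,-i(\kappa-1)q_1+(q_1-iq_2)\,],\\
Q-M&=l\,[\,\kappa(q_2+iq_1)+i(\kappa+1)q_2\,].
\end{aligned} \tag{5}$$
Thus $Q-P=l(q_1+\kappa q_2)(1+i)$, so $Q$ is also on the diagonal. The cell is counterclockwise and has area $\frac12l^2(q_1+\kappa q_2)(q_2+\kappa q_1)$.

The sides $PM$ and $MQ$ have labels $F_1$ and $F_2$, and $PQ$ is unlabelled. In each line of (5), the two summands, in order, are the legs of the ear. The ears point outward and have areas $\frac12l^2(\kappa-1)q_1^2$ and $\frac12l^2\kappa(\kappa+1)q_2^2$.

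Let $\nu(z)=\operatorname{Re}z-\operatorname{Im}z$. Then $\nu(H_{F_{p/q}}z)=q^{-2}\operatorname{Re}z+(p/q)\nu(z)$, which gives
$$\nu\big(H_{F_1}(M-P)\big)=l(p_2+\kappa p_1)=\nu\big(H_{F_2}(M-Q)\big). \tag{6}$$
The second equality is asserted only when $q_2>0$.

**Subdivision.** Put $(p_3,q_3)=(p_1+p_2,q_1+q_2)$. The new label is $F_3$. Two of the children are Farey cells:

* $PM_1T$, for the pair $(F_1,F_3)$, has scale $al$ and starts at $P$;
* $TM_2Q$, for the pair $(F_3,F_2)$, has scale $bl$ and ends at $Q$.

From (5), the definitions of $a$ and $b$, and the first two identities in (4), we get
$$\begin{aligned}
M-M_1&=\beta l\,[(q_1-iq_3)+(q_1-iq_2)],\\
M_2-M&=\beta l\,[(q_2+iq_1)+(q_2+iq_3)],\\
M_2-M_1&=\beta l\,[(q_3+iq_1)+(q_3-iq_2)].
\end{aligned} \tag{7}$$
The two points called $T$ coincide. Indeed, both lie on the diagonal, and their real parts agree because $a\kappa+b=2\beta$. The central triangle is $M_1M_2T$.

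The third child is $(Z_1,Z_2,Z_3)=(M_2,M_1,M)$. We claim that it is an Apollonian cell of scale $\beta l$ with labels $(F_1,F_2,F_3)$. It is counterclockwise by (7). Its inscribed circle is $C_4=2(F_1+F_2+F_3)-L_0$. If $X,Y$ are the two summands in the $j$th bracket of (7), then $(X-Y)^2=-q_j^2=[F_j,L_0]$. Hence
$$[F_j,C_4]=2X^2+2Y^2-(X-Y)^2=(X+Y)^2,$$
as required. Substitution in $K_j=Z_j-i\lambda s_j$ shows that the summands in (7), in order, are again the legs of the ears.

### 3.3 The subdivisions fit together

Both subdivisions create one new vertex for each side of the parent cell.

**Lemma 3.** A block is tiled by the three child cells, their ears, and a bounded number of further triangles, which we call *finished*.

*Proof.* Consider an ear with base $ZZ'$, apex $K$ and new vertex $W$. The two child ears with the same label have apexes $K^-$ and $K^+$ in the open legs $ZK$ and $KZ'$, and $W$ lies in the open segment $K^-K^+$. For Apollonian cells this follows from (3), with $W$ the midpoint. For Farey cells it follows by comparing the legs in (5) and (7), since $0<a,b,\beta<1<\kappa$.

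The ear therefore splits into four triangles: the two child ears, the corner $K^-KK^+$, and the *bite* $ZWZ'$. We declare the corner finished, and it keeps the label of the ear.

If a side has no ear, its new vertex lies in the interior of that side. For Farey cells this is clear from (5) and (7). For Apollonian cells, the new vertex is the projection of the centroid of an acute triangle onto that side.

Next, the central triangle is counterclockwise, and at each of its vertices the two adjacent child ears with the new label have legs on a common ray pointing into the triangle. For Apollonian cells these rays pass through $Z_0$, by (3). For Farey cells they are as follows:

* from $M_1$ in direction $q_3+iq_1$, passing below $T$ and above $M_2$;
* from $M_2$ in direction $-(q_3-iq_2)$, passing below $T$ and above $M_1$;
* from $T$ straight down, where $\operatorname{Re}M_1<\operatorname{Re}T<\operatorname{Re}M_2$.

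So these three ears lie in the central triangle, and any two are separated by the line through one of the rays. We triangulate what remains of the central triangle, declare it finished, and give it the new label.

Finally, the three children and the central triangle are counterclockwise. Their oriented boundaries sum to the oriented boundary of the hexagon formed by the parent cell and its bites. Counting winding numbers shows that they tile this hexagon. ∎

At stage 0, tile $\mathcal O$ by three triangles:

* the finished triangle $S$ with vertices $0,\ \alpha,\ \alpha(1+i)$;
* the Farey cell for $(0/1,1/0)$ of scale $1/\kappa$, with $P=\alpha(1+i)$, $M=1$, $Q=1+i$;
* the ear of this cell, whose apex is $\alpha$.

Obtain stage $j+1$ by subdividing every block of stage $j$. Stage $j$ has $3^j$ cells and $O(3^j)$ tiles. Sides labelled $L_2$ lie on $x=1$, and unlabelled sides lie on the diagonal.

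**Lemma 4.** There are affine maps $g_C$ with linear part $H_C$, and continuous maps $G_j:\mathcal O\to\mathbb C$ that are affine on each tile of stage $j$, with the following properties. We have $G_j=0$ on $S$, and $G_j=g_C$ on every ear or finished triangle with label $C$. Moreover,
$$G_j(x)=(x-\alpha)_+\ \text{ on }[0,1],\qquad\operatorname{Im}G_j(1+iy)=-y,\qquad\nu(G_j)=0\ \text{ on the diagonal}. \tag{8}$$
On an Apollonian cell, $DG_j$ is the map $B$ of Lemma 2.

*Proof.* At stage 0 take $g_{F_{0/1}}(z)=x-\alpha$ and $G_0(1+i)=-1-i$, and interpolate on the cell.

Now consider a subdivision with new label $C^*$. Suppose two sides of the parent have circle labels $C,C'$, common vertex $Z$, and new vertices $W,W'$. The child with vertices $W,Z,W'$ is Apollonian with labels $C,C',C^*$. Since $g_C(Z)=g_{C'}(Z)$, Lemma 2(3) for this child gives
$$g_C(W)-g_{C'}(W')=H_C(W-Z)+H_{C'}(Z-W')=H_{C^*}(W-W').$$
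Hence there is a unique affine map $g_{C^*}$ with linear part $H_{C^*}$ that agrees with $g_C$ at the new vertex of each side with a circle label $C$.

Use $g_{C^*}$ on the central triangle, keep the values at the old vertices, and interpolate on the children. Outside the hexagon of Lemma 3, change nothing. The values on the boundary of the hexagon are unchanged, except on sides lying on the diagonal or on $x=1$. So $G_{j+1}$ is continuous, and the first condition in (8) persists.

An Apollonian cell has at least two circle labels, so its derivative is $B$ by Lemma 2(3). By the same lemma, $\operatorname{Im}G_{j+1}+y$ is constant along any side of such a cell labelled $L_2$. Each new vertex on $x=1$ is joined to an old vertex by such a side. This gives the second condition.

Finally, (6) for the child $PM_1T$ gives $\nu(G_{j+1}(T))=\nu(G_{j+1}(P))=0$. This gives the third condition. ∎

### 3.4 Passing to the limit

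Define the *size* of a cell to be $\lambda\sqrt{k_4}$ or $l(q_1+\kappa q_2)$, according to its kind. By the formulas above, a block has diameter $\asymp$ size. Both the area of its cell and the total area of its ears are $\asymp\text{size}^2$.

A child of an Apollonian cell has at most $\sqrt6/3$ times its size, because $k_5\le6k_4$. The sizes of the two Farey children of a Farey cell sum to the size of the parent, and each is at least $a$ times that size. The third child has size $\lesssim$ that of the parent. Also, each subdivision finishes at least a fixed fraction of every ear. So there is $\theta<1$ such that at stage $j$
$$\text{every block has diameter}\lesssim\theta^j,\qquad\text{the blocks have total area}\lesssim\theta^j. \tag{9}$$
By (1), and since $q_3\le2\max(q_1,q_2)$, all labels at stage $j$ have curvature at most $9^j$.

The *corner cell* at stage $p$ is the Farey cell for $(p/1,1/0)$, of scale $b^p/\kappa$. Its vertex $Q$ is $1+i$. By (5), (6) and (8), its middle vertex satisfies
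$$M^{(p)}=1+i(1-b^p),\qquad1+\operatorname{Re}G_p(M^{(p)})=b^p(p+2-\alpha). \tag{10}$$
It follows that $|DG_p|\lesssim p+1$ on this cell.

The other tiles of stage $p$, and all descendants of the other cells, involve only circles with $|c|\lesssim p+1$. Since cells are uniformly nondegenerate, $G_p$ has Lipschitz constant $\lesssim p+1$. For the same reason, $|DG_j|\lesssim p+1$ outside the corner block of stage $p$, for all $j\ge p$.

The difference $G_{j+1}-G_j$ vanishes on the finished tiles and at the cell vertices of stage $j$. It is therefore $O((j+1)\theta^j)$, and $G_j$ converges uniformly to a field $G$. This field is locally Lipschitz away from $1+i$, with
$$|DG(z)|\lesssim\log\frac4{|z-(1+i)|}. \tag{11}$$

By (8), $G$ extends continuously to $[-1,1]^2$, equivariantly under the symmetries of the square. By (9), almost every point lies in a finished tile or a symmetric image of one, and there $DG$ is symmetric. So $G$ is a gradient. Define $\bar u$ by
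$$\nabla\bar u(z)=z+G(z),\qquad\bar u(1,0)=0.$$
By (8), $\bar u$ vanishes on the boundary of the square, and
$$\bar u(x,0)=\bar u(0)+\tfrac12x^2+\tfrac12(x-\alpha)_+^2\qquad(0\le x\le1). \tag{12}$$

The central patch is $(-\alpha,\alpha)^2$. There $D^2\bar u=I$, and the pattern is the constant 2. For each circle label $C$, the interior of the union of the finished triangles labelled $C$ is a patch. There $D^2\bar u=I+H_C$, and the pattern is $\Delta o_C$. The remaining patches and patterns are the symmetric images of these.

## 4. Proof of Theorem A

### Part 1

We use a contact-set argument of Alexandrov–Bakelman–Pucci type, following the idea of [PS2].

Let $U(z)=n^2\bar u(z/n)$, and let $w$ be either $u_N-U$ or $U-u_N$. Then $w=0$ on $\partial\Lambda_N$, and $|\Delta w|\lesssim\log n$ on $\Lambda_N$ by (11). Put $\varepsilon=n^{-\delta}$. Suppose that $n$ is large and $\max w\ge\varepsilon n^2$.

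*There are many contact points.* Put $\phi=w+\varepsilon|z|^2/10$. Let $X$ be the set of sites that maximize $\phi(z)-\xi\cdot z$ over $\Lambda_N\cup\partial\Lambda_N$ for some $\xi\in\mathbb R^2$ with $|\xi|\le\varepsilon n/10$. The maximum is at least $0.85\,\varepsilon n^2$, while the boundary values are at most $0.35\,\varepsilon n^2$. So $X\subset\Lambda_N$.

If $z$ is a maximizer for $\xi$, then for both coordinate vectors $\mathbf e$,
$$\phi(z+\mathbf e)-\phi(z)\le\xi\cdot\mathbf e\le\phi(z)-\phi(z-\mathbf e).$$
This confines $\xi$ to a rectangle whose two side lengths sum to $-\Delta\phi(z)\lesssim\log n$. These rectangles cover the disc $|\xi|\le\varepsilon n/10$, so
$$|X|\gtrsim\varepsilon^2n^2/\log^2n. \tag{13}$$

*No contact point lies deep inside a finished tile.* Fix a stage $j$, and put $L=24\cdot9^{3j}$ and $R=\lceil30L/\varepsilon\rceil$. Suppose $z\in X$ and $z+[-R,R]^2\subset n\tau$, where $\tau$ is a finished tile of stage $j$ or a symmetric image of one.

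By (F1) and (2), there is a recurrent function $o$ such that $U-o$ is within $L$ of an affine function on this box. For the central tiles, take an integer-valued quadratic with Hessian $I$. Let $f=u_N-o$ or $f=o-u_N$, according to the choice of $w$. Since $z$ is a maximizer, there is $\zeta\in\mathbb R^2$ such that, on the box,
$$f(z')-f(z)\le\zeta\cdot(z'-z)-\varepsilon|z'-z|^2/10+2L.$$
Choose $\mu\in\mathbb Z^2$ with $|\mu-\zeta|_\infty\le\frac12$. When $|z'-z|_\infty=R$, we get
$$f(z')-\mu\cdot(z'-z)-f(z)\le R-\varepsilon R^2/10+2L<0.$$
This contradicts Lemma 1, because $u_N$ and $o$ are both recurrent and $\mu\cdot(z'-z)$ is integer valued and harmonic.

*Conclusion.* Every point of $X$ therefore lies within distance $2R$ of a rescaled block or a rescaled tile edge of stage $j$. By (9),
$$|X|\lesssim\theta^jn^2+3^jR(n+R).$$
Take $j$ maximal with $3^{7j}\le n^{1/2}$. Then $\theta^j\lesssim n^{-\gamma}$ for an absolute constant $\gamma>0$, and $3^jR\lesssim n^{1/2+\delta}$. Fix $\delta<\min(\gamma/2,1/6)$. Comparison with (13) gives
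$$n^{-2\delta}/\log^2n\lesssim n^{-\gamma}+n^{\delta-1/2},$$
which is false for large $n$. ∎

### Part 2

Take a closed disc inside a patch with label $C$. By part 1, after a translation and the subtraction of an integer affine function, $u_N$ is within $O(n^{2-\delta})$ of $o_C$ on the rescaled disc. Apply (F2) with $\eta$ of order $n^{1-\delta/2}$ and $R$ of order $n$, enlarging $\rho$ if necessary. The exceptional fraction tends to zero.

Finitely many such discs cover all but an arbitrarily small part of the patch, which proves the claim for this patch and its symmetric images. The central patch is covered by Theorem B, whose proof uses only part 1. ∎

### Part 3

The heights are bounded, so part 1 implies that the rescaled $e_N$ converge weak-$*$ to the Laplacian of $\bar u$. By the divergence theorem, the mean height tends to $2\int_0^1\psi(y)\,dy$, where $\psi(y)=1+\operatorname{Re}G(1+iy)$.

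By (10), $\psi(1-b^p)=\psi_p:=b^p(p+2-\alpha)$. The piecewise linear interpolation of these values contributes
$$\sum_{p\ge0}(1-b)b^p(\psi_p+\psi_{p+1})=2-\alpha+\frac b{1-b^2}$$
to $2\int\psi$. The segment from $M^{(p)}$ to $M^{(p+1)}$ is the $L_2$-side of an Apollonian cell of scale $\lambda_p=(1-b)b^p/2$. It remains to account for the subdivisions of these cells.

Subdivide an Apollonian cell of scale $\lambda$ that has an $L_2$-side. Using Lemma 2, the integral of the divergence of the field is:

* before subdivision, $-\lambda^2/2$ on the cell and $\lambda^2/6$ on each of the two bites (a bite is one third of its ear);
* after subdivision, $-\lambda^2/18$ on each child and $\lambda^2/6$ on the central triangle (whose area is $\lambda^2k_4/6$).

So the flux through $x=1$ increases by $\lambda^2/6$. Two of the children again have an $L_2$-side. The total increase over all generations is therefore $\frac{\lambda^2}6\sum_{j\ge0}(2/9)^j=\frac3{14}\lambda^2$. Summing over $p$,
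$$2\int_0^1\psi=2-\alpha+\frac b{1-b^2}+\frac3{28}\cdot\frac{1-b}{1+b}.$$
The cubic equation gives $\kappa(2\kappa-1)=5-2\alpha$, so $b=(3-2\alpha)/(5-2\alpha)$. Substitution gives the stated value. ∎

## 5. Exact structure along the axes

Let $N=2m$, so that coordinates lie in $\mathbb Z+\frac12$. Define the integer-valued function
$$v(z)=u_N(z)-u_N(\tfrac12,\tfrac12)-\big(\tfrac12|z|^2-\tfrac14\big).$$
It has the symmetries of the square, and $e_N=2+\Delta v$. For $D\subset\Lambda_N$, Lemma 1 gives two principles.

**(V1)** If $g$ is integer valued, $\Delta g\le1$ on $D$, and $v\le g$ on $\partial D$, then $v\le g$ on $D$.

**(V2)** On $D$ we have $\min_{\partial D}v\le v\le\max_{\partial D}v$.

For (V2), note that both $u_N$ and $\frac12|z|^2-\frac14$ are recurrent.

Write $\square_x=\{z:|z|_\infty\le x\}$, and put
$$h(x)=v(x,\tfrac12),\qquad d(x)=v(x,x),\qquad f''(x)=f(x+1)-2f(x)+f(x-1).$$
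Lemma 5 and the convexity in Lemma 7 are due to Kaiser [K, Proposition 3.5 and Lemma 4.1]. We give short proofs of the forms we need.

**Lemma 5.** For fixed $x\le n$, the function $v(x,y)$ is nonincreasing in $y\in[\frac12,x]$.

*Proof.* For $|y|\le x\le n$, put $g(x,y)=\min_{|t|\le|y|}v(x,t)$, and extend $g$ by symmetry. Then $g\le v$. Equality holds on $\partial\Lambda_N$, because $v(n,t)$ decreases in $|t|$. By (V1), it suffices to show that $\Delta g\le1$, for then $g=v$.

Suppose $0<y<x<n$. Choose $t\in[\frac12,y]$ with $g(x,y)=v(x,t)$. Then $g(x\pm1,y)\le v(x\pm1,t)$ and $g(x,y\pm1)\le v(x,t\pm1)$. So $\Delta g(x,y)\le\Delta v(x,t)\le1$.

Now consider a diagonal site $(x,x)$. If $g=v$ there, then $\Delta g\le\Delta v\le1$ there. Otherwise $g(x,x-1)=g(x,x)$. By symmetry and (V2),
$$g(x+1,x)=\min_{\partial\square_x}v\le g(x,x).$$
Hence $\Delta g(x,x)\le0$. ∎

So $h(x)$ and $d(x)$ are the maximum and the minimum of $v$ on $\{|z|_\infty=x\}$. By (V2), on $[\frac12,n]$,
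$$h\text{ is nondecreasing},\qquad d\text{ is nonincreasing},\qquad d\le0\le h. \tag{14}$$

**Lemma 6.** Let $\frac12\le x_0<x_1\le n$, and let $f$ be integer valued on $[x_0,x_1]$. Suppose $f\ge h$ at both endpoints, and $f''\le1$ and $f\ge d$ at all interior points. Then $f\ge h$ throughout.

*Proof.* Let $D=\{(x,y):x_0<x<x_1,\ |y|<x\}$. Every point of $\partial D$ has $|y|\le x$, and either has $x\in\{x_0,x_1\}$ or lies on a diagonal. So $v(x,y)\le f(x)$ on $\partial D$. Apply (V1) with $g(x,y)=f(x)$. ∎

**Lemma 7.** We have $0\le h''(x)\le2$ for $\frac12\le x\le n-1$.

*Proof.* At $x=\frac12$, the lower bound follows from (14) and $h(-\frac12)=h(\frac12)$.

Suppose $x\ge\frac32$ and $h''(x)<0$. Then $h(x)>h(x-1)\ge0$ by (14). On $[x-1,x+1]$, let $f$ be $h$ with its value at $x$ lowered by one. Then $f''(x)\le1$ and $f(x)\ge0\ge d(x)$, which contradicts Lemma 6.

For the upper bound, put $g(x,y)=\min_{|y|\le t\le n}u_N(x,t)$. This vanishes on $\partial\Lambda_N$. Let $(x,y)\in\Lambda_N$ with $y>0$. Since $u_N\le0$ by Lemma 1, the minimum is attained at some $t<n$. Comparing the four neighbours as in Lemma 5 gives $\Delta g(x,y)\le\Delta u_N(x,t)\le3$.

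By Lemma 1, $u_N\le g$, and so $u_N(x,\frac32)\ge u_N(x,\frac12)$. Equivalently, $v(x,\frac32)-v(x,\frac12)\ge-1$. Hence
$$1\ge\Delta v(x,\tfrac12)\ge h''(x)-1.\qquad∎$$

## 6. Proof of Theorem B

Let $s$ be the largest $x\le n$ with $h(x)=0$. We first locate $s$, and then show that it determines the central square to within a bounded error.

By Theorem A(1) and (12),
$$h(x)=\tfrac12(x-\alpha n)_+^2+O(n^{2-\delta}).$$
Hence $s\le\alpha n+O(n^{1-\delta/2})$.

For the reverse inequality, let $x_1\in\mathbb Z+\frac12$ be nearest to $\alpha n$. Then $h(x_1)=O(n^{2-\delta})$. So we can choose $x_*=x_1-O(n^{1-\delta/2})$ in $\mathbb Z+\frac12$, with $x_*\le x_1$, such that
$$f(x)=\tfrac12(x-x_*)_+(x-x_*+1)$$
satisfies $f(x_1)\ge h(x_1)$. We have $f''\le1$ and $f\ge0\ge d$. Lemma 6 on $[\frac12,x_1]$ now gives $h(x_*)=0$. Thus
$$s=\alpha n+O(n^{1-\delta/2}).$$
In particular, $\frac72\le s\le n-1$ for large $N$.

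*The identity equals 2 on $\square_{s-3}$.* Suppose $d(s-2)\le-1$. Apply Lemma 6 on $[s-3,s]$ to the function with values $0,-1,-1,0$. It gives $h(s-1)\le-1$, contrary to (14). So $d(s-2)=0=h(s-2)$. Therefore $v=0$ on $\square_{s-2}$, and $e_N=2$ on $\square_{s-3}$.

*The identity is not identically 2 on $\square_s$.* Suppose it is. Then $v$ is harmonic and nonpositive on $\square_s$ and vanishes at $(\frac12,\frac12)$. By the strong maximum principle, $v$ vanishes on $\square_s$, except possibly at the four corners. But then $\Delta v(s,\frac12)=h(s+1)>0$, a contradiction.

So the largest centred square of 2's is $\square_r$ with
$$s-3\le r\le s-1. \tag{15}$$
Its side is $2r+1=\alpha N+O(N^{1-\delta/2})$. ∎

## 7. Proof of Theorem C

Define $\pi(0)=\frac12$, and $\pi(x)=|x|-\frac12$ for nonzero integers $x$. Put
$$\tilde u(x,y)=u_{2m}(\pi(x),\pi(y)),\qquad\tilde e=\Delta\tilde u\ \text{ on }\Lambda_{2m+1}.$$
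The function $\tilde u$ is integer valued and vanishes outside $\Lambda_{2m+1}$. Its second difference in the $x$ direction is zero at $x=0$. Elsewhere it equals the corresponding second difference of $u_{2m}$. The same holds in the $y$ direction. Hence, for $x,y\ne0$,
$$\tilde e(x,y)=e_{2m}(\pi(x),\pi(y)),\qquad\tilde e(x,0)=\tilde e(0,x)=1+h''(\pi(x)),\qquad\tilde e(0,0)=0.$$
By Lemma 7, the arms of the cross have heights in $\{1,2,3\}$. In particular, $\tilde e$ is stable.

Suppose $\tilde e$ has a forbidden set $F$. A union of forbidden sets is forbidden, so we may assume that $F$ is symmetric in both axes. Delete the cross and close up the four quadrants, obtaining a set $F'\subset\Lambda_{2m}$.

No remaining site loses degree, because a neighbour lost on the cross is replaced by the mirror image of the site. So $F'$, if nonempty, would be forbidden for $e_{2m}$. Hence $F$ lies in the cross.

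The set $\{(0,0)\}$ is not forbidden, so a site of $F$ farthest from the origin lies on an arm. That site has degree at most 1 in $F$ and height at least 1, a contradiction.

Thus $\tilde e$ is recurrent, and it is the Laplacian of an integer-valued function vanishing outside the grid. Therefore $\tilde e=e_{2m+1}$.

Finally, $h''=0$ on $[\frac12,s-1]$. By (15), for large $m$ the arms have height 1 throughout the central square. ∎
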